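\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Pro}[thm]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb CP}
\newcommand{\N}{\mathsf N}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Non-Singular Ricci Flows on Infinitely Many\\ Homeomorphic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ishida found, for each $\ell$, a simply connected topological 4-manifold with $\ell$ smooth structures that carry non-singular solutions to the normalized Ricci flow and infinitely many that do not, all of negative Yamabe invariant. We replace $\ell$ by infinity. The manifold $33\CP^2\#149\overline{\CP^2}$ is the first of an infinite sequence of examples. K\"ahler-Einstein surfaces cannot give such a result. Our solutions start from cusped K\"ahler-Einstein pieces glued to a collapsed elliptic surface with one multiple fibre.
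\end{abstract}

\section{Introduction}

The normalized Ricci flow on a closed oriented 4-manifold is the equation
$$\frac{\partial}{\partial t}g=-2Ric_g+\frac12\overline s_g\,g,$$
where $\overline s_g$ is the mean value of the scalar curvature $s_g$. We use the terminology of Hamilton \cite{ham} and Ishida \cite{ish}.

\begin{defn}
A solution is non-singular if it is defined for all $t\in[0,\infty)$ and its curvature tensor is uniformly bounded. It is quasi-non-singular if it is defined for all $t\in[0,\infty)$ and its scalar curvature is uniformly bounded.
\end{defn}

Write $\Y$ for the Yamabe invariant. Building on work of Fang, Zhang and Zhang \cite{fzz}, Ishida \cite{ish} showed that the existence of such solutions depends on the smooth structure. His main theorem provides, for each $\ell$, a simply connected topological 4-manifold with at least $\ell$ smooth structures carrying non-singular solutions and infinitely many carrying no quasi-non-singular solution, all with $\Y<0$. Related examples were later found with $b^+=1$ \cite{irs} and with finite cyclic fundamental group \cite{is}, and the obstructions were extended in \cite{zz,bi}.

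The solutions with $\Y<0$ in these papers come from K\"ahler-Einstein surfaces and Cao's theorem \cite{cao}. Surfaces with ample canonical bundle and given Chern numbers have finitely many diffeomorphism types \cite{gie}. That method therefore yields only finitely many smooth structures on any one topological manifold, and the manifold must change as $\ell$ grows. The recent Einstein metrics of \cite{oz,cs} have positive scalar curvature and live on standard smooth structures. This leaves the following question.

\begin{Pro}\label{Q}
Can one compact topological 4-manifold have infinitely many smooth structures which carry non-singular solutions to the normalized Ricci flow?
\end{Pro}

We know of no earlier example. Our main result answers Problem \ref{Q} and keeps all the other features of Ishida's theorem.

\begin{main}\label{A}
For every $n\ge1$, the simply connected non-spin topological 4-manifold
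$$X_n=(34n-1)\CP^2\#(150n-1)\overline{\CP^2}$$
has the following properties:
\begin{itemize}
\item $X_n$ has infinitely many smooth structures with $\Y<0$ which carry non-singular solutions to the normalized Ricci flow;
\item $X_n$ has infinitely many smooth structures with $\Y<0$ which carry no quasi-non-singular solution.
\end{itemize}
All these smooth structures can be taken to be symplectic.
\end{main}

The manifold $X_n$ has $c_1^2=2\chi+3\tau=20n$ and $\chi_h=(\chi+\tau)/4=17n$. It satisfies $2\chi>3|\tau|$ but violates Noether's inequality, so none of its smooth structures is a surface with ample canonical bundle.

The second item is an application of Ishida's obstruction, and the new content lies in the first. We construct smooth manifolds $M_{n,p}$ homeomorphic to $X_n$ by attaching $4n$ punctured quintic surfaces to an open elliptic surface with a fibre of multiplicity $p$. We study on them the rescaled Ricci flow
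\begin{equation}\label{flow}
\frac{\partial}{\partial t}g=-2E,\qquad E:=Ric_g+\tfrac12g .
\end{equation}

\begin{main}\label{B}
For all $n,p\ge1$, there is a solution of (\ref{flow}) on $M_{n,p}\times[0,\infty)$ whose curvature is bounded and whose volume stays between two positive constants.
\end{main}

The proof uses one entropy functional in two ways. On the collapsed part it approximates Lott's reduced entropy \cite{lott}, whose critical points are the twisted Einstein metrics of \cite{lott,st}. On the quintic pieces it is the expander entropy of Feldman, Ilmanen and Ni \cite{fin}, for which we prove a {\L}ojasiewicz inequality that is uniform under collapse. Such inequalities were used for the stability of compact Einstein metrics in \cite{hm,kr}. The necks between the two parts are controlled by maximum principles in the spirit of Lott and Sesum \cite{ls}. We need no rigidity of the quintic.

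Section \ref{top} constructs and distinguishes the $M_{n,p}$. Section \ref{sym} treats flows with symmetry, and Section \ref{ent} the entropy. Sections \ref{thin} and \ref{thick} control the collapsed and the K\"ahler-Einstein parts and prove Theorem \ref{B}. Theorem \ref{A} is proved in Section \ref{final}, and Section \ref{rem} lists some remaining questions.

\section{A Family of Homeomorphic Symplectic Four-Manifolds}\label{top}

Let $\overline Z\subset\CP^3$ be the quintic defined by
$$\Phi=\sum_{k=1}^3c_k\,(x_0^2x_k^3+x_k^5),\qquad(c_1,c_2,c_3)=(1,2,4).$$
The common zeros of the partial derivatives $\Phi_1,\Phi_2,\Phi_3$ are the points with $x_0=1$ and $x_k\in\{0,\pm a\}$, where $a^2=-3/5$. Among them, $\Phi_0$ vanishes only at $o=[1:0:0:0]$. So $o$ is the only singular point, and it is analytically the vertex of the cone over a smooth cubic. Put $Z=\overline Z\setminus\{o\}$.

The link of $o$ is the nilmanifold $\Sigma$ obtained by dividing the Heisenberg group, with left-invariant coframe $dx$, $dy$, $\theta=dz-3x\,dy$, by its integer lattice.

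\begin{lem}\label{Z}
\begin{enumerate}
\item $Z$ is simply connected and non-spin, with $\chi=46$ and $\tau=-29$.
\item $H^0(Z,\Omega^1\otimes K_Z)=0$.
\item $Z$ has a complete K\"ahler metric $g_Z$ with $Ric=-\frac12g_Z$. On the end $[0,\infty)\times\Sigma$ it differs by $O(\exp(-\delta e^r))$, with all derivatives and some $\delta>0$, from a complex hyperbolic cusp
$$g_c=12\,dr^2+e^{-2r}g_T+e^{-4r}\theta_c^2 .$$
Here $g_T$ is a flat metric in $(x,y)$ and $\theta_c$ is a left-invariant contact form.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\hat Z$ be the blow-up at $o$. Its exceptional curve $D$ is elliptic with $D^2=-3$. Projection from $o$ exhibits $\hat Z$ as the minimal resolution of the double plane branched along the cubic $\sum c_kx_k^3=0$ and the quintic $\sum c_kx_k^5=0$. These meet transversally, since a tangency would give a second singular point. So $\hat Z$ is diffeomorphic to a smooth double octic, which is simply connected with $\chi=46$ and $\tau=-30$. A line of $\overline Z$ through $o$ gives a sphere meeting $D$ once transversally, so $\pi_1(Z)=1$. A general hyperplane section lies in $Z$ and has square $5$.

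(2) We have $\Omega^1\otimes K_Z=T_Z(2)$. By normality, the Euler sequence and $H^1(\overline Z,\mathcal O(2))=0$, a section is given by cubic forms $a_0,\dots,a_3$ with $\sum a_k\Phi_k\in(\Phi)$. Subtracting a multiple of the Euler field, we may assume $\sum a_k\Phi_k=0$. Set $x_0=1$ and work modulo $\Phi_1,\Phi_2,\Phi_3$. The monomials with all exponents at most $3$ form a basis of this Artinian ring. As $\Phi_0$ is a unit at each of its points other than $o$, the class of $a_0$ is $\prod_k(x_k^2-a^2)$ times a polynomial of degree at most one in each variable. Since $\deg a_0\le3$, we get $a_0=0$. The quartics $\Phi_1,\Phi_2,\Phi_3$ form a regular sequence, so they have no syzygy with cubic coefficients.

(3) The divisor $K_{\hat Z}+D$ is the pull-back of the hyperplane class. It is nef, big, and positive on all curves other than $D$. Under these conditions Kobayashi \cite{kob} provides a complete K\"ahler-Einstein metric on $\hat Z\setminus D$. The Main Theorem of \cite{fhj} gives the stated asymptotics for every complete K\"ahler-Einstein metric of negative Ricci curvature near the vertex of a cone over an elliptic curve.
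\end{proof}

The Hesse pencil is a rational elliptic surface with four fibres of type $I_3$. Its smooth part lies over the four-punctured sphere $\mathbb H/\Gamma(3)$. Pull it back by a rational map $j$ of degree $n$ which is unramified over the punctures, and perform one logarithmic transformation of multiplicity $p$. We obtain a Seifert torus fibration $Y\to B$. The base is a sphere with $4n$ punctures and one cone point, so its orbifold Euler characteristic is
$$\chi(B)=1-4n+1/p .$$
The fibres are the orbits of locally defined, locally free $T^2$-actions, and the word \emph{invariant} will refer to these. Each end of $Y$ has cross-section $\Sigma$, with fibres $x=\mathrm{const}$.

Let $M=M_{n,p}$ be obtained by truncating $Y$ and attaching a truncated copy of $Z$ to each end. Since $\Sigma$ has no orientation-reversing diffeomorphism, the complex orientations of the $4n$ copies define the same orientation of $M$.

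\begin{prop}\label{topo}
$M_{n,p}$ is symplectic and homeomorphic to $X_n$, and $\Y(M_{n,p})\le-4\pi\sqrt{40n}$. For fixed $n$, each diffeomorphism type occurs for only finitely many $p$.
\end{prop}

\begin{proof}
The groups of the ends generate $\pi_1(Y)$, so $\pi_1(M)=1$. Filling in $4n$ fibres of type $I_3$, each of signature $-2$, turns $Y$ into an elliptic surface of signature $-8n$. Thus $\chi(Y)=\tau(Y)=0$, and $\chi(M)=184n$, $\tau(M)=-116n$. Freedman's theorem \cite{fre} gives the homeomorphism.

We build two symplectic forms, combining Thurston's argument \cite{thu} with the sign change used in \cite{mt,smi}. Write each neck as $[0,3]\times\Sigma$, with $Y$ on the side of $3$. We need three closed 2-forms on $M$.
\begin{itemize}
\item By the symplectic neighbourhood theorem for $D$, a K\"ahler form of $\hat Z$ can be continued along the neck as $d(\kappa\theta)$, where $\kappa'<0$ on $[0,2)$ and $\kappa=0$ on $[2,3]$. Extend it by zero and call it $\Omega$.
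\item Since $B$ is open, the fibration has a flat connection, and hence a closed form $\beta$ which is positive on the fibres over $Y$ and the necks. It extends to $M$, because $H_1(Z)=0$ makes $H^2(Z)\to H^2(\Sigma)$ onto. In particular the fibres are not null-homologous.
\item Let $\alpha$ be the pull-back of a 2-form on $B$ which vanishes up to level $1$ of the necks and satisfies $\alpha\wedge\beta>0$ beyond it.
\end{itemize}
As $\Omega\wedge\alpha=0$, the forms $\omega_\pm=\Omega\pm(\alpha+\delta\beta)$ satisfy
$$\omega_\pm^2=\Omega^2+2\delta(\alpha\pm\Omega)\wedge\beta+\delta^2\beta^2 .$$
The middle term is positive near $\{\Omega=0\}$, and $\Omega^2>0$ off that set. So $\omega_\pm$ are symplectic for small $\delta>0$. By Taubes \cite{tau}, both classes $c_1(\omega_\pm)$ are Seiberg-Witten basic classes. The bound $\Y\le-4\pi\sqrt{2c_1^2}$ is then LeBrun's \cite{leb}.

Take a metric which is invariant on $Y$ and is a product of the interval with $dx^2+dy^2+\theta^2$ on the necks. Up to homotopy, the two almost complex structures are given by the sections $\Omega^+\pm\alpha^+$ of $\Lambda^+$, and $\Omega^+\perp\alpha^+$. The difference of their Chern classes is dual to twice the locus where these sections are antipodal. Up to sign it is therefore twice the Euler class of $(\alpha^+)^\perp$ over $Y$, relative to the section $\Omega^+$ on the necks.

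This plane bundle is the tensor product of the horizontal and vertical cotangent lines, both pulled back from $B$. Relative to left-invariant frames on the necks, their degrees are $\pm\chi(B)$ and $\pm n$, the latter being the degree of the Hodge bundle. If $T_0$ is the reduced multiple fibre, we conclude that
$$c_1(\omega_+)-c_1(\omega_-)=\pm2(mp-1)\,PD[T_0]\ne0,\qquad m=4n-1\pm n\ge2 .$$
A smooth manifold has finitely many basic classes, so the divisibilities of their non-zero differences are bounded. This proves the last assertion.
\end{proof}

\section{The Ricci Flow with Symmetry}\label{sym}

Write $\Box=\partial_t-\Delta$, where $\Delta=\tr\nabla^2$ is the 4-dimensional Laplacian.

Consider first a metric with a locally free isometric $\R^2$-action. Let $h$ be the quotient metric, $da$ its area form, and $G$ the Gram matrix of a basis of the Killing fields. Put $v=\sqrt{\det G}$ and $w=\log v$. The conformal class of $G$ defines a map $j$ to $\mathbb H$, which we give the metric $g_{\mathbb H}$ of curvature $-2$. Set
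$$P=\tfrac12dw^2+j^*g_{\mathbb H},\qquad e=\tr_hP,\qquad J\,da=2j^*da_{\mathbb H},\qquad q=\tfrac12\big|[e_1,e_2]^{vert}\big|^2,$$
where $e_1,e_2$ is an orthonormal horizontal frame. Then $e\ge J$, with equality everywhere exactly when $dw=0$ and $j$ is holomorphic. O'Neill's formulas (see \cite[\S4]{lott}) give
\begin{gather}
S:=s+2\Delta w-|\nabla w|^2=s_h-e-q,\label{S}\\
(Ric+\nabla^2w)|_{hor}=(\tfrac12s_h-q)h-P,\qquad\tr Ric|_{vert}=q-\Delta w.\label{blocks}
\end{gather}
Hence $\Box w=-1-q$ along (\ref{flow}). When $q=0$ and $dw=0$, the vertical Ricci tensor is a non-zero multiple of the tension field of $j$.

If $q=0$, $dw=0$, $S=-1$ and $j$ is holomorphic, we call the metric an \emph{elliptic soliton}. In this case $\Delta_h\log e=s_h+2e=3e-1$ where $e>0$. If the metric is complete and $e$ is bounded, the Omori-Yau maximum principle gives
\begin{equation}\label{third}
e\le\tfrac13,\qquad-1\le s_h\le-\tfrac23 .
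\end{equation}
Interior estimates for $j$ then bound $|Rm|$ by a universal constant.

Next let $\N$ be the Heisenberg group or $\R^3$, and fix a central Killing field $\zeta\ne0$. By an \emph{$\N$-solution} we mean a complete $\N$-invariant solution of (\ref{flow}) on $\R\times\N$ for which the curvature, its derivatives, and the quantities $\lambda,\nu$ below are bounded. Let $L$ be the shape operator of the orbits, $H=\tr L$, and let a prime denote the covariant derivative along the unit normal. In an orthonormal left-invariant frame with $e_3=\zeta/|\zeta|$, put
$$\lambda=|L|^2,\qquad\mu=2(L_{13}^2+L_{23}^2)\le\lambda,\qquad\nu=\tfrac12|[e_1,e_2]|^2 .$$

\begin{lem}\label{evol}
On an $\N$-solution we have
$$\Box\log|\zeta|=-\tfrac12-\nu-\mu,\qquad\Box\lambda\le\lambda-2\lambda^2-8\nu\mu-2|L'|^2,$$
and, unless $\N$ is abelian, $\Box\log\nu=1-6\nu-4\mu$.
\end{lem}

\begin{proof}
The first formula follows from $\Box|\zeta|^2=-2|\nabla\zeta|^2-|\zeta|^2$, valid for any Killing field. The orbits have Ricci tensor $Ric_\N=\nu(2e_3\otimes e_3-I)$, so their volume density $V$ satisfies $\Box\log V=\nu-\frac32$. Since $\nu$ is a constant multiple of $|\zeta|^4/V^2$, we get the last formula.

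The tangential, normal and mixed parts of $Ric+\nabla^2\log V$ are $Ric_\N-L'$, $-\lambda$ and $\operatorname{div}L$. Varying $L$ along the flow modified by $\nabla\log V$ gives
$$\Box\lambda=\lambda-2\lambda^2-2|L'|^2-2\langle L,Ric_\N'\rangle-4|\operatorname{div}L|^2 .$$
Here $|\operatorname{div}L|^2=\nu\mu$. From $\nu'=2\nu(2L_{33}-H)$ and $\zeta'=L\zeta$ we get $\langle L,Ric_\N'\rangle=2\nu(2L_{33}-H)^2+2\nu\mu$.
\end{proof}

\begin{prop}\label{neck}
\begin{enumerate}
\item On an $\N$-solution, $\lambda$ and $\nu$ never exceed the larger of $\frac12$ and their initial suprema. On an ancient one, $\lambda\le\frac12$ and $\nu\le\frac16$.
\item Let $\R^2\subset\N$ contain $\zeta$, and let $v$ be its area density. On an ancient $\N$-solution, $b=v/|\zeta|$ is not bounded above.
\item Suppose $E=0$. Then the normal can be chosen so that $H>0$. Moreover $H^2\ge\frac43$, and $H'>0$ wherever $H^2\notin\{\frac43,\frac32\}$. If $H^2=\frac43$ somewhere, the metric is complex hyperbolic.
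\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply the maximum principle to $\Box\lambda\le\lambda-2\lambda^2$ and $\Box\nu\le\nu-6\nu^2$.

(2) The function $\Psi=\log b+\lambda$ satisfies
$$\Box\Psi\le\big(-\tfrac12+\nu+\mu+\lambda-2\lambda^2-8\nu\mu\big)-2|L'|^2 .$$
The bracket is affine in $\nu\in[0,\frac16]$. At $\nu=0$ it equals $-2(\lambda-\frac12)^2-(\lambda-\mu)$, and at $\nu=\frac16$ it is at most $-\frac13+\frac18$. Hence $\Box\Psi\le0$.

Suppose $b$ is bounded above. Translating in space and time and passing to a limit, we may assume that $\Psi$ attains its supremum. By the strong maximum principle, $\Psi$ is constant at earlier times. Then $\nu=0$, $\lambda=\mu=\frac12$ and $L'=0$. The equality $\lambda=\mu$ forces $L_{33}\equiv0$, whereas $L'=0$ gives $(L_{33})'=\mu\neq0$. This is a contradiction.

(3) The solution is static, hence ancient. The Einstein equations give
$$H'=\tfrac12-\lambda\ge0,\qquad H'+H^2=\tfrac32-\nu\ge\tfrac43 .$$
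So $H$ does not vanish, and we take it positive. It is non-decreasing, and $H'\to0$ along a sequence tending to $-\infty$, so $H^2\ge\frac43$. If $H'$ vanishes somewhere, the strong maximum principle gives $\lambda\equiv\frac12$. Then $H$ and $\nu$ are constant, and Lemma \ref{evol} gives $\nu\mu=0$ and $\nu\in\{0,\frac16\}$. Thus $H^2\in\{\frac32,\frac43\}$. If $H^2=\frac43$ at some point, then $H'=0$ there, so $\nu\equiv\frac16$, $\mu=0$ and $L_{33}=H/2$. Now $\lambda=\frac12$ forces $L=\mathrm{diag}(H/4,H/4,H/2)$, which is the metric $g_c$.
\end{proof}

\section{The Expander Entropy with a Potential}\label{ent}

For a closed 4-manifold $(M,g)$ and an arbitrary smooth function $w$, define
$$\W(g,w,\varphi)=\int_M(\varphi-w-s-|\nabla\varphi|^2)e^{-\varphi}d\mu_g,\qquad\W(g,w)=\sup_\varphi\W(g,w,\varphi).$$
Here and below, local estimates are made on balls pulled back by the exponential map, so they do not involve the injectivity radius.

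\begin{lem}\label{W}
The supremum is attained at a unique $\varphi$, which solves
\begin{equation}\label{EL}
\mathcal T(\varphi):=s+2\Delta\varphi-|\nabla\varphi|^2-\varphi+w+1=0,
\end{equation}
and $\W(g,w)=\int e^{-\varphi}$. The function $f=\varphi-w$ and its derivatives are bounded in terms of bounds for $Rm$, $\nabla w$ and their derivatives. If $\varphi_0-w$ is bounded, then
\begin{equation}\label{conc}
c\int(\varphi-\varphi_0)^2e^{-w}\le\W(g,w)-\W(g,w,\varphi_0)\le C\int\mathcal T(\varphi_0)^2e^{-w},
\end{equation}
with $c,C>0$ depending only on these bounds. If $g$ solves (\ref{flow}) and $w$ depends smoothly on $t$, then
\begin{equation}\label{mono}
\frac d{dt}\W(g,w)=-\int_M\big(2|E+\nabla^2\varphi|^2+\Box w\big)e^{-\varphi}d\mu_g .
\end{equation}
\end{lem}

\begin{proof}
With $S=s+2\Delta w-|\nabla w|^2$, equation (\ref{EL}) reads
$$2\Delta f-2\langle\nabla w,\nabla f\rangle-|\nabla f|^2-f+S+1=0 .$$
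The constants $\pm\sup|S+1|$ are barriers, and the equation is semilinear in $e^{-f/2}$. This gives a solution and its estimates. The linearization is invertible, so the solution depends smoothly on parameters.

In terms of $\rho=e^{-\varphi}$, the functional is $-\int\rho\log\rho$ plus a concave functional, and its gradient is $-\mathcal T$. So the solution is the unique maximizer. The strict concavity of the first term gives the left side of (\ref{conc}). Concavity also bounds the middle of (\ref{conc}) by $\int\mathcal T(\varphi_0)(\rho_0-\rho)$, and the Cauchy-Schwarz inequality with the left side gives the right side.

To differentiate in $t$ we may vary the maximizer in any way, so we let $\partial_t(\rho\,d\mu)=-\Delta\rho\,d\mu$ at the given time. Put $\mathcal F=\int(s+|\nabla\varphi|^2)\rho$. Perelman's formula \cite{per} gives $\dot{\mathcal F}=2\int|Ric+\nabla^2\varphi|^2\rho+\mathcal F$. Also $\frac d{dt}\int\varphi\rho=-\mathcal F-2\int\rho$ and $\frac d{dt}\int w\rho=\int(\Box w)\rho$. These combine to (\ref{mono}).
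\end{proof}

\section{Curvature Bounds on the Collapsed Part}\label{thin}

Fix $n$ and $p$. We construct a sequence of solutions $g_i(t)$ of (\ref{flow}) on $M$, and show in this section and the next that they have the required properties for large $i$. Constants never depend on $i$ or $t$, and $o(1)$ refers to $i\to\infty$, uniformly in $t$. Let $Z(R)$ be the union of the $4n$ copies of $Z$ truncated at $r=R$, and put $\eps_i=e^{-i/2}$.

\subsection*{The initial metrics}

Let $h_1$ be the complete conformal orbifold metric on $B$ with $s_{h_1}=-1$. The energy density $e_1$ of $j:B\to\mathbb H/\Gamma(3)$ is bounded, by the Schwarz lemma. For $h=e^{2\psi}h_1$, the equation $s_h-e=-1$ becomes $2\Delta\psi=e^{2\psi}-1-e_1$. Constants are barriers, so there is a solution which is bounded with all derivatives.

In an end of $Y$, write $j=3x+\sqrt{-1}\,\sigma$. Give $Y$ the invariant metric with base $h$, with fibres of conformal type $j$ and area $e^{-3R}$, and with a fixed connection for which $\partial_x,\partial_\sigma$ are horizontal in the ends. There the metric is uniformly comparable, with all derivatives, to
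$$\sigma^{-2}(d\sigma^2+dx^2)+e^{-3R}(\sigma\,dy^2+\sigma^{-1}\theta^2).$$
Near $\sigma=e^R$ this is comparable to $g_c$ near $r=R$. Cut $Y$ and the copies of $Z$ at these places, and interpolate over a neck of unit length. With $R=i^2$ this defines $g_i(0)$. These metrics have uniform bounds for all derivatives of curvature, agree with $g_Z$ on $Z(2i)$, and satisfy
\begin{equation}\label{init}
\int_M|E|^2\le Ce^{-3i^2}.
\end{equation}

\subsection*{Almost invariant fibrations}

A \emph{fibration} for a metric $g$ on $M$ consists of an embedding $\Theta$ of the truncated $Y$ into $M$ and an invariant metric $\bar g$ on its domain. We require the image to be the part of $M$ beyond a graph over $\{r=i\}$ of $C^1$-norm at most $\frac12$. Let $\Lambda\cong\mathbb Z^2$ be the period lattice of the local action and $v$ its covolume. Let $b=v/|\zeta|$, where $\zeta$ is a shortest non-zero vector of $\Lambda$. The fibres have diameter at most $Cb$. We attach three numbers to a fibration:
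$$\text{its \emph{error} }\|\Theta^*g-\bar g\|_{C^{10}},\qquad\text{its \emph{size} }\sup b,\qquad\text{its \emph{twist} }\sup|\nabla X|/|X|,$$
where $X$ ranges over the Killing fields of the action. The metric $g_i(0)$ has a fibration with error and size $O(e^{-i})$ and bounded twist.

Suppose error and size tend to zero, while twist and curvature derivatives stay bounded. Then the local data of the fibration are determined by $g$ and by $\Lambda$, viewed as a group of short loops. Indeed, let $\gamma_1,\gamma_2$ be a reduced basis of $\Lambda$ at a point. On a local cover, the displacement fields $X_a(x)=\exp_x^{-1}(\gamma_ax)$, normalized at that point, converge smoothly along subsequences. Their limits are those of the corresponding normalized Killing fields of $\bar g$. So $v$ and $b$ are determined up to factors $1+o(1)$, and the twist up to $o(1)$.

The next lemma is a simple case of the symmetrization of Cheeger, Fukaya and Gromov \cite{cfg}.

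\begin{lem}\label{renew}
Let $g_i$ be metrics with uniformly bounded curvature derivatives and $\|g_i-g_Z\|_{C^3(Z(2i))}\to0$. Suppose they have fibrations with error $o(1)$, bounded twist and size at most $2\eps_i$. Then for large $i$ they have fibrations with the same lattice $\Lambda$ of short loops, bounded twist, and error $O(\eps_i)$.
\end{lem}

\begin{proof}
Each fibre translation is generated by a Killing field which is $O(\eps_i)$ together with its derivatives, by the twist bound and $\nabla^2X=Rm*X$. So a tensor which is bounded in $C^{k+1}$, with respect to an invariant metric with enough bounded curvature derivatives, differs from its fibre average by $O(\eps_i)$ in $C^k$.

We first enlarge the domain. Near the boundary, $\log v+3r$ is $C^1$-close to a constant. Cut along a level set of $v$ near $r=i+1$. Prolong $\Theta$ along normal geodesics up to $r=i-2$, interpolating in a collar, and extend the action as a product. Averaging gives an invariant metric which is $o(1)$-close to $\Theta^*g_i$ in $C^5$ on the larger domain.

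Abresch's smoothing \cite[Theorem 1.12]{cfg} is local and preserves isometries. It replaces this metric by an invariant metric $g'$ which is as $C^1$-close as we wish and has uniform bounds for all curvature derivatives. Mollify the identity map from $\Theta^*g_i$ to $g'$ by the centre of mass construction \cite{kar}, at a small fixed scale. The resulting map has uniformly bounded derivatives of all orders and is $C^1$-close to the identity on local covers. It is therefore joined to the identity through local diffeomorphisms, and away from the boundary this homotopy is an isotopy which preserves $\Lambda$.

Compose $\Theta$ with the inverse of this map. The new pull-back of $g_i$ is bounded in $C^{11}$ with respect to $g'$, so its average has error $O(\eps_i)$. Finally, cut along a level set of $v$ near $r=i$. Only fibred collars have been added or removed.
\end{proof}

Let $K$ be a large constant, to be fixed in Proposition \ref{close}. Run the flow from $g_i(0)$ in time steps of length $\eps_i$. Call a time $t\in\eps_i\mathbb N$ \emph{good} if:
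\begin{enumerate}
\item[(G1)] $|Rm|\le K$ on $M\times[0,t]$;
\item[(G2)] $\|g_i-g_Z\|_{C^3(Z(2i))}\le1/i$ on $[0,t]$;
\item[(G3)] the current fibration has error at most $\sqrt{\eps_i}$, twist at most $K$ and size at most $\eps_i$.
\end{enumerate}
Shi's estimates \cite{shi} and the initial bounds control all derivatives of curvature. So if $t$ is good and $i$ is large, the flow extends to $t+\eps_i$ with these bounds at most doubled. We then replace the fibration using Lemma \ref{renew}, which restores the error bound. Let $T_i\le\infty$ be the first time which is not good. From now on all times lie in $[0,T_i]$, and our aim is to show that $T_i=\infty$ for large $i$.

Let $B_i$ denote the base orbifold at a given time. Its curvature is bounded. Its boundary curves may be taken to have length $o(1)$ and bounded geodesic curvature.

\begin{lem}\label{limit}
Let $(x_i,t_i)$ be points of the fibred region whose distance from its boundary tends to infinity. After passing to a subsequence and to covers of larger and larger neighbourhoods, the flows $g_i(t_i+t)$, $t\le0$, converge to a complete solution with a free isometric $\R^2$-action. It is ancient if $t_i\to\infty$, and one of the following holds:
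\begin{enumerate}
\item[(a)] $(B_i,x_i)$ converges to a complete 2-orbifold;
\item[(b)] the limit is an $\N$-solution with $\R^2\subset\N$, and the shortest vector of $\Lambda$ at $x_i$ converges, after normalization, to a central field.
\end{enumerate}
\end{lem}

\begin{proof}
If $B_i$ does not collapse at $x_i$, unwrapping the fibres gives a lower injectivity radius bound, and Hamilton's compactness theorem \cite{comp} yields (a). Deck transformations are isometries at all times, so the limit action is isometric at all times.

Otherwise $x_i$ lies in a long thin annulus, since $B_i$ is oriented, has bounded curvature and has at most one cone point, of fixed order. We unwrap this annulus too. Its monodromy lies in $\Gamma(3)$ and moves $j(x_i)$ by $o(1)$. It is therefore trivial, or unipotent and fixes the shortest vector. The corresponding deck transformation, corrected by a fibre translation, tends to the identity. Its powers converge to a one-parameter group which acts freely on the limit base and normalizes $\R^2$ unipotently. Together they generate $\N$. The twist bound and the Riccati equation on the complete base bound $\lambda$ and $\nu$.
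\end{proof}

\subsection*{The entropy of the base}

Patch the functions $\log|X_1\wedge X_2|$ by a partition of unity in space-time with bounded derivatives. Across $i\le r\le i+1$, where $\log v=-3r+O(1)$, join the result to $2i-5r$, with $r$ extended smoothly over $Z$. We get a smooth function $w_i$ on $M\times[0,T_i]$ whose derivatives of positive order are bounded. Up to additive constants, it converges smoothly to $\log v$ in every limit of Lemma \ref{limit}.

The measure $e^{-w_i}d\mu$ has mass $o(1)$ on $Z(i+1)$, and elsewhere it projects to $(1+o(1))\,da$. Put
$$\W_i(t)=\W(g_i(t),w_i),\qquad\W_*=4\pi n-4\pi\chi(B).$$
By Lemma \ref{W}, a bound for $\W_i$ bounds the area of $B_i$. The map $j$ has degree $n$, it sends $\partial B_i$ to short loops around the cusps, and $\mathbb H/\Gamma(3)$ has area $2\pi$. Hence $\int J\,da=4\pi n+o(1)$. As long as $\W_i$ is bounded, (\ref{S}) and the Gauss-Bonnet formula give
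\begin{equation}\label{GB}
\W(g_i,w_i,w_i)=-\int_MSe^{-w_i}d\mu=\W_*+\int_{B_i}(e-J+q)\,da+o(1).
\end{equation}

\begin{prop}\label{sol}
We have $\W_i(t)\le\W_*+o(1)$. Every limit of type (a) is an elliptic soliton at each time.
\end{prop}

\begin{proof}
By (\ref{conc}), (\ref{GB}) and the construction of $g_i(0)$, we have $\W_i(0)\to\W_*$. If the first claim fails, there are $\delta\in(0,1)$ and, along a subsequence, first times $t_i$ with $\W_i(t_i)=\W_*+\delta$.

We evaluate (\ref{mono}) for $t\le t_i$. The function $f=\varphi-w_i$ has bounded derivatives, so it is invariant up to $o(1)$. By (\ref{blocks}), up to $o(1)$, the horizontal block of $E+\nabla^2\varphi$ is
$$Q=\big(\tfrac12(s_h+1)-q\big)h-P+\nabla^2f,$$
and its vertical block has trace $1+\xi$, where $\xi=q-\Delta w+\langle\nabla w,\nabla\varphi\rangle$. Let $Q^\circ$ be the trace-free part of the vertical block. Integration by parts gives $\int\xi e^{-\varphi}=\int qe^{-\varphi}+o(1)$. Since $\Box w=-1-q$, we obtain
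\begin{equation}\label{diss}
\frac d{dt}\W_i\le-\int_{B_i}\big(2|Q|^2+2|Q^\circ|^2+\xi^2+q\big)e^{-f}da+o(1).
\end{equation}
It follows that $t_i\to\infty$, and that the integral in (\ref{diss}) tends to zero at $t=t_i$. Its integrand has bounded gradient. So it vanishes identically in all limits of type (a) at time $t_i$. By volume comparison, it also vanishes in all limits based outside a subset of $B_i$ of area $o(1)$.

In such a limit, $q=0$, and $\tr Q=0$ says $S+1+\Delta_hf=0$. With (\ref{EL}) this gives $\Delta_hf-|\nabla f|^2=f$, so $f=0$ by the Omori-Yau principle. Hence
$$S=-1,\qquad P=\tfrac e2h,\qquad\Delta_hw=0 .$$

In case (a), the limit base is complete of finite area, hence parabolic. The harmonic function $w$ has finite Dirichlet integral, so it is constant. Then $j$ is harmonic and weakly conformal, so it is holomorphic or antiholomorphic. A non-constant antiholomorphic map from a parabolic surface covers $\mathbb H/\Gamma(3)$ up to a null set. It would contribute at least $8\pi$ to $\int(e-J)$, which (\ref{GB}) excludes as $\delta<1$. So the limit is an elliptic soliton, and (\ref{third}) holds.

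In case (b), $P(X,X)=\nu$ for the unit horizontal vector $X$ tangent to the $\N$-orbit. The limit is ancient, so $e=2\nu\le\frac13$, and again $s_h\le-\frac23$.

Thus, outside a subset of area $o(1)$, we have $s_h\le-\frac12$ and $|S+1|+q=o(1)$. Now use the thick-thin decomposition of surfaces with bounded curvature and area. Along a subsequence, $B_i$ is the union of finitely many domains exhausting limits of type (a) and a bounded number of annuli. The boundaries of the annuli have length $o(1)$ and bounded geodesic curvature. By Gauss-Bonnet, $\int s_h=o(1)$ over the annuli, so their area is $o(1)$. Consequently $\int(e-J+q)$ and $\int(S+1)^2$ tend to zero. By (\ref{conc}) and (\ref{GB}), $\W_i(t_i)\to\W_*$, a contradiction.

The first claim, (\ref{GB}) and (\ref{conc}) now show that $\int(e-J+q)$ and $\int f^2$ are $o(1)$ at all times. A limit of type (a) therefore has $e=J$, $q=0$ and $f=0$, and $S=-1$ by (\ref{EL}).
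\end{proof}

\begin{prop}\label{close}
If $K$ is large enough, then for large $i$ neither (G1) nor (G3) fails at $T_i$.
\end{prop}

\begin{proof}
On $Z(3i/2)$ the metric is close to $g_Z$. There the curvature and twist have bounds independent of $K$, and $b=O(e^{-i})$. Elsewhere we use Lemma \ref{limit}.

Limits of type (a) have universal curvature and twist bounds, by Proposition \ref{sol} and (\ref{third}). A limit of type (b) is ancient or starts from a limit of the $g_i(0)$. By Proposition \ref{neck}(1), it has $\lambda,\nu\le C_0$, where $C_0$ denotes constants independent of $K$. This bounds the twist by $C_0$. Shi's estimate gives $|\nabla Rm|\le C_0K^{3/2}$, so the Riccati equation gives $|L''|\le C_0K^{3/2}$. Interpolation along normal geodesics yields $|L'|\le C_0K^{3/4}$, and hence
$$|Rm|\le C_0(|L'|+\lambda+\nu)\le C_0K^{3/4}.$$
We fix $K$ so that all these bounds are less than $K/2$.

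Suppose finally that $b(x_i,T_i)>\eps_i$. Initially $b=O(\eps_i^2)$, and lengths change by a bounded factor in bounded time, so $T_i\to\infty$. Let $\zeta$ be the shortest vector of $\Lambda$ at $(x_i,T_i)$. Then $v/(\eps_i|\zeta|)$ converges to a positive bounded function on an ancient limit. In case (b), this contradicts Proposition \ref{neck}(2). In case (a), the vertical Ricci tensor vanishes, so at each point this function is proportional to $e^{-t/2}$ and is unbounded as $t\to-\infty$.
\end{proof}

\section{A {\L}ojasiewicz Inequality and the Proof of Theorem \ref{B}}\label{thick}

It remains to verify (G2). Norms without a subscript are $L^2$-norms. For a 1-form $\psi$ with values in $\Lambda^+$, put $\D\psi=(d^*\psi,\sqrt2\,d^-\psi)$, using the Levi-Civita connection. The operator $\D$ is elliptic.

\begin{lem}\label{model}
\begin{enumerate}
\item $\D$ has no $L^2$-kernel on $(Z,g_Z)$.
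\item On $(\R\times\Sigma,g_c)$, compactly supported left-invariant sections $\psi$ and functions $f$ satisfy $\|\psi\|\le C\|\D\psi\|$ and $\|f\|\le C\|df\|$.
\end{enumerate}
\end{lem}

\begin{proof}
On a K\"ahler surface, $\Lambda^+$ is the parallel sum of a trivial line and the canonical bundle. So $\psi$ splits into a real 1-form $\alpha$ and forms $\beta',\beta''$ of types $(1,0)$ and $(0,1)$ with values in the canonical bundle. When $Ric=-\frac12g$, the Weitzenb\"ock formula gives $\D^*\D=\nabla^*\nabla-\frac32$ on $\beta'$ and $\D^*\D=\nabla^*\nabla+\frac12$ on $\beta''$. Also $2\|\nabla^{0,1}\beta'\|^2=\|\nabla\beta'\|^2-\frac32\|\beta'\|^2$. Hence
$$\|\D\psi\|^2=\|d\alpha\|^2+\|d^*\alpha\|^2+2\|\nabla^{0,1}\beta'\|^2+\|\nabla\beta''\|^2+\tfrac12\|\beta''\|^2 .$$

(1) By completeness the identity applies to the $L^2$-kernel. Thus $\beta''=0$, and $\beta'=0$ by Lemma \ref{Z}(2). As $\pi_1(Z)=1$, the form $\alpha$ is the differential of a harmonic function with finite Dirichlet integral. Since $Z$ has finite volume, $\alpha=0$.

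(2) We use Hardy's inequality $\int f^2e^{kr}dr\le4k^{-2}\int(f')^2e^{kr}dr$ for $k\ne0$. For functions take $k=-4$. For $\alpha=\alpha_0dr+\alpha_1dx+\alpha_2dy+\alpha_3\theta_c$, apply it to $e^{-4r}\alpha_0$ with $k=4$ and to $\alpha_1,\alpha_2$ with $k=-2$. The $dx\wedge dy$ component of $d\alpha$ controls $\alpha_3\theta_c$ pointwise.

For $\beta'$, use the Siegel domain $\rho=\operatorname{Im}z_2-|z_1|^2>0$ and write
$$\beta'=(f_1(\rho)\,dz_1+f_2(\rho)\,\partial\rho)\otimes dz_1\wedge dz_2 .$$
Up to constants, $\|\beta'\|^2$ is $\int(\rho|f_1|^2+\rho^2|f_2|^2)d\rho$. The derivative in the direction $\bar z_2$ contributes $\int(\rho^3|f_1'|^2+\rho^4|f_2'|^2)d\rho$, so Hardy's inequality applies again.
\end{proof}

Fix a non-negative bump function $\chi_k\not\equiv0$ in the $k$th copy of $Z$, for $k=1,\dots,4n$.

\begin{lem}\label{gap}
For large $i$ and each $t$, there is a set $\mathcal B\subset M$ with $\vol\mathcal B\le C\|E\|^2$ such that, for all $\psi$ and $f$,
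\begin{align*}
\|\psi\|^2&\le C\|\D\psi\|^2+C\int_{\mathcal B}|\psi|^2,\\
\|f\|^2&\le C\|df\|^2+C\int_{\mathcal B}f^2+C\sum_k\Big(\int\chi_kf\Big)^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $U$ be the set of points $x$ such that $|E|\le\delta$ on $B(x,1/\delta)$. Since $\nabla E$ is bounded, volume comparison shows that any fixed neighbourhood of $M\setminus U$ has volume at most $C_\delta\|E\|^2$.

Elliptic solitons do not satisfy $E=0$. So if $\delta$ is small and $R$, $i$ are large, Lemma \ref{limit} and Proposition \ref{sol} show that each point of $U\setminus Z(R)$ is the centre of a long neck with small cross-sections. The neck is as close as we wish to a quotient of a metric from Proposition \ref{neck}(3). (For $r\le3i/2$ this follows directly from the closeness to $g_Z$.)

These necks join up to form disjoint tubes. As $H>1$, the volume of the cross-sections is exponentially monotone along each tube. So the volume of a tube is at most $C$ times that of the unit segment at its wide end. That end meets either $\partial Z(R)$ or a fixed neighbourhood of $M\setminus U$. The tubes of the second kind thus have total volume at most $C\|E\|^2$.

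A tube of the first kind starts with $H^2$ close to $\frac43$. Fix a small $\delta'>0$. By Proposition \ref{neck}(3) and compactness, the model metrics have $H'\ge c(\delta')>0$ when $H^2-\frac43\in[\delta',2\delta']$. So if $\delta$ is small enough and $R$, $i$ are large enough, $H^2$ cannot rise through this interval as we move towards the narrow end. The whole tube is then as close as we wish to $g_c$, with its complex orientation. Let $\mathcal B$ be a large fixed neighbourhood of the complement of $Z(R)$ and these tubes.

Given a length $l$, the inequalities of Lemma \ref{model}(2) hold, with a constant independent of $l$, for all sections supported in a segment of length $l$ of such a tube, provided the parameters above are chosen suitably. Otherwise a normalized sequence of counterexamples would be bounded in $H^1$ for the normalized measure. As the cross-sections shrink, its lifts would converge strongly in $L^2_{loc}$ to a left-invariant counterexample.

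Take a partition of unity $\sum\phi_a^2=1$ along the tubes with $\sum|\nabla\phi_a|^2\le C/l^2$, and fix $l$ large. We obtain the two inequalities with an additional integral of $|\psi|^2$, respectively $f^2$, over a fixed $Z(R')$. If this term could not be dropped, we could normalize it to $1$ and let $i\to\infty$. The limit would be a non-zero element of the $L^2$-kernel of $\D$ on a copy of $Z$, or a non-zero constant with $\int\chi_kf=0$. Neither exists.
\end{proof}

\begin{thm}\label{loj}
For large $i$ and all $t\in[0,T_i]$,
$$0\le\W(g_i(t),1)-160\pi^2n\le C\|E\|^2 .$$
\end{thm}

\begin{proof}
Choose $\rho$ so that $\sqrt\rho$ minimizes the Yamabe quotient, with value $Y_{[g]}\le-4\pi\sqrt{40n}$. Since $-\rho\log\rho-\rho\ge-\rho^2$ and $\int(s\rho+4|\nabla\sqrt\rho|^2)\le Y_{[g]}\|\rho\|$, we have $\W(g,1)\ge|Y_{[g]}|\,\|\rho\|-\|\rho\|^2$. Scaling $\rho$ gives the lower bound $Y_{[g]}^2/4\ge160\pi^2n$.

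For the upper bound, put $u=\tr E=s+2$ and $A=W^++s/12$, so that $\tr A=-\frac12+\frac u4$. Let $\sigma_2$ be the second elementary symmetric function of $A$. The Gauss-Bonnet and signature formulas give
$$160\pi^2n=8\pi^2(2\chi+3\tau)=\int(1-u-8\sigma_2)+O(\|E\|^2).$$
On the other hand, (\ref{conc}) with $\varphi_0=0$ gives $\W(g,1)=\int(1-u)+O(\|E\|^2)$. So it suffices to prove $\int\sigma_2=O(\|E\|^2)$. We do this by constructing almost parallel self-dual forms.

Let $\omega$ be the K\"ahler form of $g_Z$, scaled to unit length, and put $\varpi_k=\chi_k\omega^+/\int\chi_k$. Let $\eta_k\in\Gamma(\Lambda^+)$ minimize $\|\nabla\eta\|^2$ subject to $\int\langle\eta,\varpi_l\rangle=\delta_{kl}$ for all $l$. Then
$$\nabla^*\nabla\eta_k=\sum_l\Big(\int\langle\nabla\eta_k,\nabla\eta_l\rangle\Big)\varpi_l .$$
Cutting off $\omega^+$ near $r=i$ shows that $y:=\sum\|\nabla\eta_k\|^2=o(1)$. The parallel sections of $\Lambda^+$ on $Z$ are the multiples of $\omega$. So $\eta_k\to\delta_{kl}\,\omega$ uniformly on compact subsets of the $l$th copy. Away from the supports of the $\chi_l$, the function $|\eta_k|^2$ is subharmonic. Hence $\eta_k$ is uniformly bounded on $M$, and so is $\nabla\eta_k$ by local estimates.

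Let $F$ be the curvature of $\Lambda^+$. Its part $F^-$ is the trace-free Ricci tensor, and $F^+$ is $A$. For $\psi=\nabla\eta_k$ we have $d\psi=F\eta_k$, so $\|\D\psi\|^2\le Cy^2+C\|E\|^2$. Lemma \ref{gap} gives $y\le Cy^2+C\|E\|^2$. Since $y=o(1)$ and $\|\nabla\psi\|\le C(\|\D\psi\|+\|\psi\|)$, we obtain
\begin{equation}\label{par}
\|\nabla\eta_k\|+\|F^+\eta_k\|\le C\|E\| .
\end{equation}

For $\eta=\eta_k$, put $a(\eta)=(\tr A)|\eta|^2-\langle A\eta,\eta\rangle$. The Hodge Laplacian on $\Lambda^+$ is $\nabla^*\nabla+2(\tr A-A)$, so $\int a(\eta)=O(\|\nabla\eta\|^2)$. Writing $A$ in block form with respect to $\R\eta\oplus\eta^\perp$, we find pointwise
$$|a(\eta)|+|\sigma_2||\eta|^2\le C|F^+\eta|,\qquad\sigma_2|\eta|^2=\big(-\tfrac12+\tfrac u4\big)a(\eta)+O(|F^+\eta|^2).$$
By (\ref{par}), $\int\sigma_2|\eta|^2=O(\|E\|^2)$ and $\|\sigma_2|\eta|^2\|\le C\|E\|$.

Finally, choose $\vartheta=\sum c_k|\eta_k|^2$, with $c_k=1+o(1)$, so that $\int\chi_l(1-\vartheta)=0$ for all $l$. Lemma \ref{gap} gives $\|1-\vartheta\|\le C\|E\|$. Therefore
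$$\int\sigma_2=\int\sigma_2\vartheta+\int\sigma_2\vartheta(1-\vartheta)+\int\sigma_2(1-\vartheta)^2=O(\|E\|^2).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\varphi$ be the maximizer for $\W(g_i(t),1)$, and put $\Delta_\varphi=\Delta-\nabla\varphi\cdot\nabla$. Equation (\ref{EL}) says
$$\tr(E+\nabla^2\varphi)=\varphi-\Delta_\varphi\varphi .$$
As $\varphi$ and its derivatives are bounded, integration by parts and Bochner's formula give $\|\nabla^2\varphi\|\le C\|E+\nabla^2\varphi\|$. So (\ref{mono}) yields $\frac d{dt}\W(g_i,1)\le-c\|E\|^2$. By Theorem \ref{loj}, the quantity $\W(g_i,1)-160\pi^2n$, and with it $\int_t^{T_i}\|E\|^2$, is at most $Ce^{-ct}\|E(0)\|^2$. The tensor $E$ solves $\partial_tE=\Delta_LE-E$, where $\Delta_L$ is the Lichnerowicz Laplacian, so $\frac d{dt}\|E\|^2\le C\|E\|^2$. With (\ref{init}) we get
$$\|E(t)\|^2\le Ce^{-3i^2-ct}.$$

Unit balls centred in $Z(2i)$ have volume at least $ce^{-8i}$, and all derivatives of $E$ are bounded. By interpolation, $\|E(t)\|_{C^3(Z(2i))}\le Ce^{-c'(i^2+t)}$ for some $c'>0$. Integrating (\ref{flow}) gives
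$$\|g_i(t)-g_Z\|_{C^3(Z(2i))}\le Ce^{-c'i^2}<1/i$$
for large $i$. So (G2) does not fail at $T_i$, and Proposition \ref{close} shows that $T_i=\infty$.

Fix such an $i$. The curvature is bounded by (G1), and the volume is bounded below by (G2). From $\Box u=2|E|^2-u$ we get $u\ge-Ce^{-t}$. Since $\frac d{dt}\vol=-\int u$, the volume is bounded above.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{final}

We use the following case of Ishida's obstruction, which rests on LeBrun's curvature estimates.

\begin{thm}[{\cite[Sections 4 and 5]{ish}}]\label{ob}
Let $X$ be a closed symplectic 4-manifold with $b^+(X)\ge2$ and $c_1^2(X)>0$. If $3k>c_1^2(X)$, then $X\#k\overline{\CP^2}$ has $\Y<0$ and carries no quasi-non-singular solution to the normalized Ricci flow.
\end{thm}

\begin{prop}\label{non}
$X_n$ has infinitely many symplectic smooth structures with $\Y<0$ which carry no quasi-non-singular solution.
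\end{prop}

\begin{proof}
We use Gompf's symplectic sum \cite{gom}. Let $C$ be a surface of genus $3$ with standard curves $a_k,b_k$, $k\in\mathbb Z/3$. The six Lagrangian tori $a_k\times a_k$ and $b_k\times b_{k+1}$ in $C\times C$ are disjoint and homologically independent. They become symplectic after a perturbation of the form. Sum along five of them with the elliptic surface $E(1)$, and along the sixth with $E(8)$. Each sum kills the loops on the torus, so the result $V$ is simply connected, with $\chi=172$ and $\tau=-104$.

Let $T\subset V$ be parallel to $a_1\times a_1$. Its meridian is the commutator of the generators of the punctured torus $b_1\times b_1$. One of these is freely homotopic, in the complement of $T$, to a loop on $b_1\times b_2$. So $V\setminus T$ is simply connected.

Sum $n$ copies of $(V,T)$ with $T^2\times S^2$ along $n$ fibres. A further fibre $T'$ has simply connected complement and is parallel to a fibre of an elliptic summand. Perform knot surgery on $T'$ with the $(2,2m+1)$ torus knot. By Fintushel and Stern \cite{fs}, the result $V_m$ is simply connected and symplectic, and its Seiberg-Witten invariant is the previous one multiplied by the Alexander polynomial in $\exp(2[T'])$. So $V_m$ has two basic classes which differ by $m'[T']$ with $m'\ge4m$.

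We have $c_1^2(V_m)=32n<3\cdot12n$, so Theorem \ref{ob} applies to $V_m\#12n\overline{\CP^2}$. This manifold is simply connected and non-spin with $\chi=184n$ and $\tau=-116n$, hence homeomorphic to $X_n$. By the blow-up formula and the finiteness of the set of basic classes, infinitely many diffeomorphism types occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{topo}, the $M_{n,p}$ give infinitely many symplectic smooth structures on $X_n$ with $\Y<0$. Let $g(t)$ be the solution from Theorem \ref{B}. The metrics $\vol(g(t))^{-1/2}g(t)$, with the time parameter $\int_0^t\vol(g)^{-1/2}dt$, solve the normalized Ricci flow. As the volume stays between positive constants, this solution is defined for all time and has bounded curvature. This proves the first item. The second is Proposition \ref{non}.
\end{proof}

\section{Concluding Remarks}\label{rem}

Our solutions remain collapsed along $Y$, and they do not produce Einstein metrics on $M_{n,p}$. We do not know whether one topological 4-manifold can have infinitely many smooth structures with Einstein metrics.

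The spin analogue of Theorem \ref{A} is not addressed here, since Proposition \ref{non} uses blow-ups. We also do not know whether every Ricci flow on the manifolds of that proposition becomes singular in finite time.

\end{document}
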